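# Birth of Heterodimensional Cycles near Arbitrary Cycles with a Tangency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which homoclinic and heteroclinic tangencies of a diffeomorphism give rise to heterodimensional cycles. Let $K$ consist of finitely many periodic orbits of equal index and finitely many orbits joining them cyclically, at least one of them non-transversely. We prove that a $C^r$-small perturbation ($1\le r\le\infty$) creates a heterodimensional cycle near $K$, unless the dynamics near $K$ reduce to a surface, or to a manifold on which the map or its inverse contracts areas. In the excluded cases no $C^1$-small perturbation creates one. This proves, for all such cycles, a conjecture of Li and Turaev. We deduce that a tangency in the homoclinic class of a hyperbolic SRB measure leads to robust heterodimensional dynamics whenever the two largest Lyapunov exponents have a positive sum.

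## 1 Introduction

Homoclinic tangencies and heterodimensional cycles are the two standard obstructions to hyperbolicity, and it is natural to ask when the first produces the second. A heterodimensional cycle consists of two hyperbolic periodic orbits with different indices (unstable dimensions) and two orbits joining them in opposite directions. The difference of the indices is its co-index.

Cycles of co-index one can always be made robust. A diffeomorphism has *robust heterodimensional dynamics* if it has two basic sets of different indices such that the unstable set of each meets the stable set of the other, and this persists in a $C^1$ neighbourhood. By [LT24, Theorem A], every $C^r$ diffeomorphism with a cycle of co-index one is a $C^r$ limit of such diffeomorphisms. The case $r=1$ is due to Bonatti and Díaz [BD08].

A tangency cannot produce a heterodimensional cycle if the dynamics near it reduce to an invariant surface, or if they contract all two-dimensional areas. Li and Turaev conjectured in [LT24, Section 1.3] that, with very few exceptions, nothing else prevents the birth of such cycles at a homoclinic or heteroclinic bifurcation. The same problem is Question 2(a) of Barrientos, Díaz and Pérez [BDP22].

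The closest earlier result is due to Li, Li, Shinohara and Turaev [LLST22]. It solves the problem for one generic orbit of tangency to one periodic orbit, where cycles appear only if a leading multiplier is non-real. Other known cases are a symmetric pair of tangencies [LT20], a tangency connected to a pre-existing blender [BDP22], and tangencies leading to a Hopf bifurcation [To25]. In the $C^1$ topology, cycles are obtained from a lack of domination in [BCDG13].

In this paper we solve the problem for every cycle of periodic orbits of equal index. The numbers of periodic and connecting orbits are arbitrary, the tangencies may have any order and corank, and no condition of genericity or symmetry is imposed (Theorem 1). We then show that large entropy rules out the exceptional cases, which gives a criterion for attractors (Theorem 2 and Corollary 1). Flows and the analytic topology are not considered.

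The main idea comes from the work of Li and Turaev on Shilnikov loops [LT17] (see also [Tu96, Li17]). There two loops meet the same strong-stable leaf. This *coincidence* destroys the centre manifold and supplies the fragile connection of a heterodimensional cycle, while the expansion of areas supplies the other connection. We show that this mechanism is universal: every failure of the centre manifold reduction can be turned into a coincidence by a small perturbation.

### 1.1 Problem setting

Let $f$ be a $C^r$ diffeomorphism, $1\le r\le\infty$, of a closed manifold of dimension at least 3. A *non-transverse cycle* is a set $K$ formed by

- finitely many hyperbolic periodic orbits, the *vertices*, all with the same unstable dimension $u$ and stable dimension $s$;
- finitely many further orbits, the *edges*, each lying in $W^u(O)\cap W^s(O')$ for some vertices $O,O'$, possibly equal.

We require that any vertex can be reached from any other by a directed path of edges, and that at least one edge is a non-transverse intersection.

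We identify a vertex $O$ with one of its points and write $T_0$ for the period map near it. Let $\lambda$ and $\gamma$ be *leading* multipliers of $O$, that is, nearest to the unit circle from inside and from outside. We call $O$ *s-simple* if only one multiplier, counted with multiplicity, has modulus $|\lambda|$.

If $O$ is s-simple, then $W^s(O)$ is foliated by strong-stable leaves of dimension $s-1$. Two points lie in one leaf exactly when their $T_0$-orbits approach each other at an exponential rate strictly faster than $|\lambda|^n$. There is also a unique continuous invariant field of $(u+1)$-planes along $W^u(O)$ which at $O$ is spanned by the unstable subspace and the eigenline of $\lambda$.

Thus, at a point of an edge from $O$ to $O'$ with s-simple ends, we have two flags
$$V\subset V',\qquad F'\subset F .$$
Here $V$ is tangent to $W^u(O)$, $V'$ is the above $(u+1)$-plane, $F$ is tangent to $W^s(O')$, and $F'$ is tangent to the strong-stable leaf. Consider the following conditions.

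**(C1)** Every vertex is s-simple.

**(C2)** $V'\cap F'=\{0\}$ on every edge.

**(C3)** No strong-stable leaf contains two different points of $K$.

An edge violating (C2) is said to have a *flip*. If (C3) fails, then either two different edges meet one leaf, which we call a *coincidence*, or some edge meets the leaf $W^{ss}(O)$ through a vertex. Indeed, if $z$ and $T_0^jz$ share a leaf, then $z$ converges to $O$ at the strong rate.

We call $K$ *s-reducible* if (C1)–(C3) hold, and *u-reducible* if it is s-reducible for $f^{-1}$. These properties are automatic when $s=1$ and $u=1$, respectively. An s-reducible cycle lies in a locally invariant, normally contracting manifold of dimension $u+1$ (see Section 3.1).

The cycle is *exceptional* in any of the following three cases.

**(E1)** $K$ is both s-reducible and u-reducible.

**(E2)** $K$ is u-reducible, and $|\lambda\gamma|<1$ at every vertex.

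**(E3)** $K$ is s-reducible, and $|\lambda\gamma|>1$ at every vertex.

In case (E1) the dynamics reduce to a surface. In cases (E2) and (E3) they reduce to a manifold on which $f$, respectively $f^{-1}$, contracts areas.

### 1.2 An example

In dimension three, let $O_1$ have multipliers $\frac1{10},\frac12,3$, and let $O_2$ have multipliers $\frac1{10}e^{\pm i\theta},2$. A generic homoclinic tangency of either point is exceptional, by (E1) for $O_1$ and by (E2) for $O_2$. However, no non-transverse cycle passing through both points is exceptional. Hence a single quadratic heteroclinic tangency in such a cycle produces heterodimensional cycles, although neither saddle does so on its own. The same holds for a homoclinic tangency of $O_1$ together with a homoclinic orbit lying in $W^{ss}(O_1)$.

## 2 Results

### 2.1 Cycles born from a tangency

**Theorem 1.** *Let $K$ be a non-transverse cycle of a $C^r$ diffeomorphism $f$, $1\le r\le\infty$.*

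*(a) If $K$ is exceptional, then it has a neighbourhood that contains no heterodimensional cycle of any diffeomorphism sufficiently $C^1$-close to $f$.*

*(b) If $K$ is not exceptional, then for every neighbourhood $U$ of $K$ there are diffeomorphisms arbitrarily $C^r$-close to $f$ with a heterodimensional cycle of co-index one in $U$. Consequently, $f$ is a $C^r$ limit of diffeomorphisms with robust heterodimensional dynamics.*

In particular, the answer does not depend on $r$.

If $K$ is not exceptional, then, after replacing $f$ by $f^{-1}$ if necessary,
$$K \text{ is not s-reducible and has a vertex with } |\lambda\gamma|\ge1. \tag{1}$$
Under (1) we obtain a cycle with indices $u$ and $u+1$.

Let us outline the proof of (b). We first join all vertices by transverse orbits, losing neither the tangency nor the violation of (C1)–(C3). Next, we convert this violation into a coincidence of two homoclinic orbits $\Gamma,\Gamma'$ of one saddle $P$ with $|\lambda\gamma|>1$, where $\Gamma$ is an orbit of tangency.

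Unfolding $\Gamma$ creates a periodic point $Q$ of index $u+1$, as in [GST08]. The expansion of areas makes $W^u(Q)$ large enough to meet $W^s(P)$. Finally, $W^s(Q)$ is close to the strong-stable leaf through $\Gamma$. By the coincidence this leaf meets $\Gamma'\subset W^u(P)$, so one more perturbation closes the cycle.

### 2.2 Cycles born from a strange attractor

Let $\mathfrak m$ be an ergodic invariant measure without zero Lyapunov exponents. Denote its smallest positive exponent by $\chi^+$ and its largest negative exponent by $-\chi^-$. A hyperbolic periodic orbit $O$ is *homoclinically related* to $\mathfrak m$ if the Pesin unstable and stable manifolds of almost every point meet $W^s(O)$ and $W^u(O)$, respectively, transversely.

On a surface, Ruelle's inequality gives $h(\mathfrak m)\le\min(\chi^+,\chi^-)$. We show that this bound holds in every dimension for measures related to a tangency, unless robust heterodimensional dynamics are nearby.

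**Theorem 2.** *Let $f$ be $C^r$, $2\le r\le\infty$. Suppose that a periodic orbit homoclinically related to $\mathfrak m$ has a homoclinic tangency, and that*
$$h(\mathfrak m)>\min(\chi^+,\chi^-).$$
*Then $f$ is a $C^r$ limit of diffeomorphisms with robust heterodimensional dynamics.*

**Corollary 1.** *In Theorem 2, the entropy condition holds if $\mathfrak m$ is an SRB measure whose two largest Lyapunov exponents, counted with multiplicity, have a positive sum.*

*Proof.* The entropy of an SRB measure is the sum of its positive exponents [LS82]. If there are at least two of them, then $h(\mathfrak m)>\chi^+$. If there is one, then $h(\mathfrak m)=\chi^+>\chi^-$. ∎

The corollary covers every hyperbolic SRB measure with two positive exponents. It also covers every hyperbolic SRB measure of an attractor with an area-expanding two-dimensional centre-unstable bundle, such as a discrete Lorenz attractor. For the latter, the cycles of [LT20] required a symmetric pair of tangencies. The existence of the measure and of a related tangency are hypotheses here. Some condition on the exponents is necessary, because area-contracting maps have no heterodimensional cycles.

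## 3 Proof of Theorem 1

### 3.1 The exceptional cycles

We use the following theorem of Bonatti and Crovisier [BC16, Section 1.1]. Let a compact invariant set $K$ have a dominated splitting $E^{ss}\oplus E^c$ with $E^{ss}$ uniformly contracted, and let no strong-stable leaf meet $K$ twice. Then $K$ lies in a locally invariant $C^1$ manifold $S$ tangent to $E^c$ along $K$. Moreover, there is a neighbourhood $U$ of $K$ such that, for every $g$ that is $C^1$-close to $f$, all orbits of $g$ contained in $U$ lie in a locally invariant manifold $S_g$ that is $C^1$-close to $S$.

Let $K$ be s-reducible. By (C2), the spaces $F'$ and $V'$ form an invariant splitting over $K$. Their transversality implies that along each edge both converge, in both time directions, to their values at the vertices. The splitting is therefore continuous. It is dominated because it is so at the vertices, and edges spend a bounded time away from the vertices. By (C3) the theorem applies, with $\dim S=u+1$.

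Take $U$ small, so that the directions normal to $S_g$ are contracted. A periodic orbit of $g$ in $U$ then has index at most $u+1$. If its index is $u+1$, it is a repeller in $S_g$, and no other orbit contained in $U$ tends to it. Thus a heterodimensional cycle in $U$ can involve only indices $\le u$. Symmetrically, if $K$ is u-reducible, it can involve only indices $\ge u$. This settles (E1).

In case (E3), some iterate of $f^{-1}$ contracts all two-dimensional areas tangent to $S$ along $K$, since this holds at the vertices. The property persists for $g$ in a small $U$. So a periodic orbit in $U$ has at most one stable multiplier along $S_g$, and its index is $\ge u$. Again there are no heterodimensional cycles. Case (E2) is symmetric, and (a) is proved.

### 3.2 Local perturbations and linearising coordinates

From now on we assume (1) and fix $U$. We make finitely many perturbations, each arbitrarily small in $C^r$, and keep the letters $f$ and $K$ for the result. We add to $K$ orbits lying in $U$ whenever convenient.

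A point $z$ of an edge is isolated in $K$. We may compose $f$ with a diffeomorphism $\tau$ close to the identity and supported in a small ball around $z$. This does not affect the other edges or the vertices. We use three such perturbations.

**(P1)** If $\tau(z)=z$, then $K$ is unchanged, and so are its coincidences. The 2-jet of $\tau$ at $z$ is at our disposal, so we can move the flags relative to each other. In particular, we can make any edge transverse. We can also make any non-transverse edge *quadratic*: $V\cap F$ is a line, and the scalar equation to which the intersection problem reduces has a root of multiplicity exactly two.

**(P2)** A translation along the stable manifold shifts the future of the edge and keeps its past. A translation along the unstable manifold does the opposite. Neither affects whether the edge is transverse.

**(P3)** A translation by $\mu$ across $V+F$ unfolds a quadratic tangency.

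**Lemma 1.** *We can assume that $f$ is $C^\infty$, that (1) holds with $|\lambda\gamma|>1$, and that near each vertex*
$$T_0(\zeta,y)=(D\zeta,By),\qquad \zeta\in\mathbb R^s,\ y\in\mathbb R^u,$$
*with distinct multipliers. The leading unstable multipliers are one real number or one non-real pair. A vertex that is not s-simple has exactly two leading stable multipliers, either $|\lambda|e^{\pm i\theta}$ with $\theta/\pi$ irrational, or $\pm\lambda$.*

*Proof.* Approximate $f$ by a smooth map and adjust the derivatives at the vertices. At a vertex that is not s-simple, keep two leading stable multipliers of equal modulus; a multiple real multiplier can be turned into a non-real pair. Make the logarithms of the different moduli rationally independent. Then there are no resonances, and $T_0$ is smoothly linearisable [St58].

The edges may have been broken. However, the local invariant manifolds, the leaves and the flags depend continuously on the map in the $C^1$ topology. For each edge, choose points of the new local unstable and stable manifolds near a point of its far past and a point of its far future. If (C1) holds and (C3) fails, choose the future points so as to reproduce the coincidence, or the point of $W^{ss}(O)$. Join each pair of points by a small translation at an intermediate point of the edge. Then restore the relative position of the tangent spaces and flags by (P1). ∎

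At an s-simple vertex we write $\zeta=(x,\xi)$ and $D=\mathrm{diag}(\lambda,A)$. The strong-stable leaves are $\{x=\mathrm{const},\,y=0\}$. At every vertex, $E$ denotes the spectral projection of $\mathbb R^u$ onto the leading unstable eigenspace.

The next lemma is a standard form of the inclination lemma.

**Lemma 2.** *Let $f_\nu$, $|\nu|\le\nu_0$, be a smooth family with linear local maps and with a path of edges depending continuously on $\nu$. Suppose the edges are transverse, except possibly one that occurs once and is quadratic for all $\nu$. Unfold this one by a parameter $\mu$.*

*Then, for large $n$, there is an edge that follows the path and makes $n$ iterations of $T_0$ near each intermediate vertex. If the path is transverse, so is the new edge. Otherwise the new edge exists at $\mu=\mu_n(\nu)$ and is quadratic. The new edge and $\mu_n$ are continuous in $\nu$. As $n\to\infty$, uniformly in $\nu$, we have $\mu_n\to0$ and the points of the new edge tend to the corresponding points of the path.*

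*Proof.* The map $T_0^n$ takes a graph $\zeta=\sigma(y)$ to the graph $\zeta=D^n\sigma(B^{-n}y)$. The latter tends to $W^u_{loc}$ in $C^2$, uniformly in the parameters. The same holds for $T_0^{-n}$ and graphs over $W^s_{loc}$.

Carry the unstable manifold of the first vertex forwards, and the stable manifold of the last vertex backwards, up to the quadratic edge (or to any edge of a transverse path). We get two discs that converge in $C^2$ to the two discs meeting at that edge. The implicit function theorem gives the result. ∎

### 3.3 Transverse connections between the vertices

**Lemma 3.** *We can assume, in addition, that every vertex is joined to every vertex, itself included, by infinitely many transverse orbits in $U$.*

*Proof.* By Lemma 2 it suffices to obtain a closed path of transverse edges through all vertices.

Choose a non-transverse edge $\Gamma$, from $O$ to $O'$. If (C1) holds and some non-transverse edge has a flip, choose such an edge. By (P1), make all other edges transverse and make $\Gamma$ quadratic. Then include $f=f_0$ in a family $f_t$, $t\ge0$, of perturbations (P1) for which $\Gamma$ is transverse when $t>0$.

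This can be done without losing a flip on $\Gamma$:

- If there is $0\ne w\in V\cap F'$, we keep $w\in V$ and arrange $V'\cap F=\mathbb Rw$. For $t>0$ we turn $V$ inside $V'$ away from $w$.
- If $V\cap F'=\{0\}$, then $V'=V\oplus\mathbb Rv$ with $v\in F'$. We keep this relation, make $V\cap F$ a line, and for $t>0$ tilt this line out of $V+F$.

Thus $K$ is invariant, and is not s-reducible, for every $f_t$.

Consider the path formed by $\Gamma$, a shortest path from $O'$ to $O$, and $\Gamma$ again. Let $(w_i)_{i\in\mathbb Z}$ be the pseudo-orbit that follows it, with $n$ iterations near each intermediate vertex and a jump in the middle of each such passage.

Fix $\epsilon>0$ so small that each vertex and each edge is the only orbit of $f_0$ staying $\epsilon$-close to it at all times. This is possible because transverse and quadratic intersections are isolated. Define the compact set
$$C_n=\{(t,z):\ 0\le t\le t_0,\ \ \mathrm{dist}(f_t^iz,w_i)\le\epsilon\ \text{ for all } i\}.$$
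Its points give orbits in $U$ that go from $O$ to $O'$ and do not belong to $K$.

If $t_0$ is small and $n$ is large, all the distances in this definition are less than $\epsilon/2$. Otherwise we could shift to the offending time and let $t\to0$ and $n\to\infty$. The limit would be an orbit of $f_0$ that is $\epsilon$-close to a vertex or an edge and differs from it.

By Lemma 2, $C_n$ has a point with $t=t_0$ when $n$ is large. There are two cases.

Suppose some point of $C_n$ with $t>0$ gives a non-transverse orbit. Then we take this $f_t$ and add the orbit to $K$. All the old edges are now transverse, as required.

Otherwise each point of $C_n$ with $t>0$ continues to nearby $t$, and stays in $C_n$ by the bound $\epsilon/2$. The projection of $C_n$ to $(0,t_0]$ is then open and closed, so $C_n$ has a point with $t=0$. It gives a new edge of $f_0$ from $O$ to $O'$. We make this edge transverse by (P1) and keep the tangency $\Gamma$. ∎

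### 3.4 Creation of a coincidence

**Lemma 4.** *If (C1) holds, we can assume, in addition, that $K$ has a coincidence.*

*Proof.* Suppose first that an edge has a point $z\in W^{ss}_{loc}(O)$. Another edge ending at $O$ has points with arbitrarily small coordinate $x$. By (P2) we shift $z$ onto the leaf of one of them.

It remains to treat an edge $\Gamma_1$ with a flip, going from $O$ to $O'$. Take its points $M^-=(0,0,y^-)\in W^u_{loc}(O)$ and $M^+\in W^s_{loc}(O')$. Let $T_1$ be the iterate of $f$ that takes $M^-$ to $M^+$.

Take another, transverse, edge ending at $O$. By (P2), we can assume that it has a point $(x_0,\xi_0,0)$ with $x_0\neq0$. The $n$-th image of the unstable disc through this point contains a disc $L_n$ near $M^-$ of the form
$$x=\lambda^n(x_0+o(1)),\qquad \xi=o(\lambda^n), \tag{2}$$
where the small terms are functions of $y$ that are small in $C^2$.

*Case 1: $V\cap F'=\{0\}$.* Let $\pi(x,\xi,y)=(x,y)$ near $O'$. Let $J$ be the derivative of $\pi T_1$ at $M^-$ with respect to $(x,y)$. It is singular because of the flip, and it is injective on the $y$-space. So its range is the image of the $y$-space.

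Choose a vector $v$ such that $\hat v=\pi\, DT_1v$ is outside this range. Precede $T_1$ by the map $z\mapsto z+\nu x v$ near $M^-$. This map fixes $W^u_{loc}(O)$ pointwise, so it changes neither $\Gamma_1$ nor whether $\Gamma_1$ is transverse.

We look for a point of $L_n$, with $y=y^-+\lambda^nw$, whose image has the same projection as $M^+$. By (2), after division by $\lambda^n$ the equation is
$$x_0J(1,0)+J(0,w)+\nu x_0\hat v+o(1)=0 .$$
The limit is an invertible affine equation for $(w,\nu)$, and its solution has $\nu=0$. Hence for large $n$ there is a solution with $\nu$ small. It gives a new edge that meets the leaf through $M^+$.

*Case 2: there is $0\ne w\in V\cap F'$.* Now $\Gamma_1$ is non-transverse. By (P1) we assume that it is quadratic and that $V'\cap F=\mathbb Rw$. Then $V'+F$ is the whole tangent space.

Introduce a parameter $\nu$ that keeps the tangency and turns $w$ inside $F$, so that the $x$-component of $w$ at $M^+$ equals $\nu$. Unfold the tangency by $\mu$.

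The disc $T_1(W^u_{loc}(O))$ is tangent to $W^s_{loc}(O')$ at $\mu=0$. By (2), the disc $T_1(L_n)$ is tangent to it at $\mu=\lambda^n(c(\nu)+o(1))$. Here $c(\nu)\neq0$, because $x_0\ne0$ and $V'\not\subset V+F$.

The two discs are $C^2$-close, so they cross $W^s_{loc}(O')$ for $\mu$ on the same side of their respective tangency values. Therefore, at one of the two values of $\mu$, one disc is tangent to $W^s_{loc}(O')$ and the other crosses it at two points. The choice of this value is the same for all $|\nu|\le\nu_0$.

As $n\to\infty$, the two crossing points tend to $M^+$, and the chord between them tends in direction to $w$. Order them along $w$. The difference of their $x$-coordinates then has opposite signs at $\nu=\pm\nu_0$, so it vanishes for some $\nu$. We replace $\Gamma_1$ by the three edges just found. Two of them have a coincidence, and the third is non-transverse. ∎

### 3.5 Reduction to one saddle

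**Lemma 5.** *We can assume, in addition, that $K$ has an s-simple vertex $P$ with $|\lambda\gamma|>1$.*

*Proof.* Suppose the vertex $O$ with $|\lambda\gamma|>1$ is not s-simple. Take a transverse homoclinic orbit of $O$. Let $P_n$ be the periodic orbits that follow it once and make $n$ iterations near $O$. They lie in $U$ and are joined to $O$ in both directions by transverse orbits in $U$.

Near $O$, parametrise the stable spaces of $P_n$ by $\zeta$ and the unstable spaces by $y$. The derivative of the period map acts on these spaces as $G_nD^n$ and $G_n'B^n$, where $G_n\to G$ and $G_n'\to G'$ are the invertible transition maps along the homoclinic orbit. In particular, the unstable multipliers of $P_n$ have modulus at least $c|\gamma|^n$.

Let $\Pi$ be the spectral projection onto the leading stable plane, and let $G_0$ be the restriction of $\Pi G$ to this plane. By (P1), we can take $G_0$ generic. Along subsequences, $|\lambda|^{-n}D^n$ tends to $J\Pi$. In the non-real case $J$ can be any rotation, and in the real case it can be either the identity or a reflection.

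We choose $J$ so that $JG_0$ has real eigenvalues with different non-zero moduli. In the non-real case we make $JG_0$ symmetric; the moduli differ since $G_0$ is not conformal. In the real case we make its determinant negative; the moduli differ since its trace is non-zero.

These two numbers are the non-zero eigenvalues of $GJ\Pi$. Hence, for large $n$ in the subsequence, $P_n$ is s-simple and its leading stable multiplier has modulus at least $c|\lambda|^n$. Since $c^2|\lambda\gamma|^n>1$, we can add $P=P_n$ to $K$, with transverse edges to and from $O$, and apply Lemma 1 again. The vertex $O$ remains not s-simple. ∎

**Lemma 6.** *After a further small perturbation, $P$ has three different homoclinic orbits $\Gamma,\Gamma',\Gamma_0$ in $U$ with the following properties.*

1. *$\Gamma$ is non-transverse and has a coincidence with $\Gamma'$.*
2. *$\Gamma_0$ is transverse.*
3. *$\Gamma$ and $\Gamma_0$ have points $(0,0,y^-)$ and $(0,0,y_0)$ in $W^u_{loc}(P)$ with $Ey^-\ne0$ and $Ey_0\neq0$. If $\gamma$ is real, these two vectors have the same direction.*

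*Proof.* We select a vertex $O$ and two edges $\Gamma_1,\Gamma_2$ ending at it, with points $z_1,z_2\in W^s_{loc}(O)$.

- If (C1) holds, these are the coincident edges of Lemma 4, and $z_1,z_2$ lie in one leaf.
- Otherwise $O$ is a vertex that is not s-simple, and $\Gamma_1,\Gamma_2$ are transverse. By (P2), we assume that $z_1-z_2$ has non-zero components along both leading eigenvectors.

By (P1) we leave exactly one non-transverse edge $\Gamma_*$ and make it quadratic. We name the edges so that $\Gamma_*\ne\Gamma_2$.

Take a further transverse edge $\Gamma_3$ from $O$ to $P$. Near its point in $W^u_{loc}(O)$, the manifold $W^s(P)$ contains a graph $y=\eta(\zeta)$. Let $\chi(\zeta)$ be the coordinate $x$, near $P$, of a fixed high iterate of $(\zeta,\eta(\zeta))$. By (P1) we assume that $\ell=d\chi(0)$ does not vanish on any leading eigenvector of $D$.

We now introduce a parameter $\nu$, $|\nu|\le\nu_0$.

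- If (C1) holds, $\nu$ shifts the coordinate $x$ of $z_2$, by (P2).
- If the leading multipliers of $O$ are $|\lambda|e^{\pm i\theta}$, we replace $\theta$ by $\theta+\nu$.
- If they are $\pm\lambda$, we replace them by $\lambda(1+\nu)$ and $-\lambda(1-\nu)$.

In the last two cases we change $D$ in the linearising chart, with a cut-off, and use (P3) to keep $\Gamma_*$ a quadratic tangency. The map near $P$ does not depend on $\nu$.

Using Lemma 3, choose three closed paths at $P$, all of whose edges other than $\Gamma_*$ are transverse.

- The first starts with a new transverse edge $\Gamma_4$, contains $\Gamma_*$ once, and ends with $\Gamma_1,\Gamma_3$.
- The second avoids $\Gamma_*$, does not start with $\Gamma_4$, and ends with $\Gamma_2,\Gamma_3$.
- The third avoids $\Gamma_*$ and starts with $\Gamma_4$.

By (P2), we assume that $Ey\neq0$ at a point of $\Gamma_4\cap W^u_{loc}(P)$.

At $\mu=\mu_n(\nu)$, Lemma 2 gives homoclinic orbits $\Gamma,\Gamma',\Gamma_0$ that follow these three paths. The first is non-transverse and the other two are transverse. Property 3 holds for large $n$, because $\Gamma$ and $\Gamma_0$ both start close to $\Gamma_4$.

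The orbits $\Gamma$ and $\Gamma'$ begin their last passage near $O$ at points with stable coordinates $z_{1,n}\to z_1$ and $z_{2,n}\to z_2$. They have a coincidence at $P$ if the continuous function
$$\Delta_n(\nu)=\chi(D^nz_{1,n})-\chi(D^nz_{2,n})=\ell D^n(z_1-z_2)+o(\|D^n\|)$$
vanishes. All quantities here depend on $\nu$. We check that $\Delta_n$ changes sign for suitable large $n$.

- If (C1) holds, then $\Delta_n=\lambda^n(c\nu+o(1))$ with $c\ne0$.
- In the non-real case, $\Delta_n=|\lambda|^n\big(c(\nu)\cos(n\theta+n\nu+\varphi(\nu))+o(1)\big)$ with $c(\nu)\neq0$.
- In the remaining case, one leading multiplier dominates at $\nu=\nu_0$ and the other at $\nu=-\nu_0$. They have opposite signs, so one of the two parities of $n$ gives a change of sign.

Thus $\Delta_n(\nu)=0$ for some $\nu$. ∎

### 3.6 A periodic point of index $u+1$

From now on all coordinates and multipliers refer to $P$. Take the points
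$$M^-=(0,0,y^-)\in\Gamma,\qquad M^+=(x^+,\xi^+,0)\in\Gamma,\qquad M'=(x^+,\xi',0)\in\Gamma' .$$
Let $T_1$ be the iterate of $f$ that takes $M^-$ to $M^+$.

By (P1) we arrange that $V\cap F=V'\cap F$ is a line not contained in $F'$. Then $\Gamma$ has no flip. So $T_1(x,\xi,y)=(\bar x,\bar\xi,\bar y)$ can be written near $M^-$ in the cross form
$$x=\phi_1(\bar x,\bar y,\xi),\qquad y=\phi_2(\bar x,\bar y,\xi),\qquad \bar\xi=\phi_3(\bar x,\bar y,\xi).$$
The tangency means that $\phi_1=\partial_{\bar x}\phi_1=0$ at $(x^+,0,0)$. At this point put
$$d=\tfrac12\partial^2_{\bar x}\phi_1,\qquad p=\partial_{\bar y}\phi_1,\qquad q=\partial_{\bar x}\phi_2,\qquad v=\partial_{\bar x}\phi_3 .$$

The covector $p$ and the vector $q$ are non-zero, since $\partial(\phi_1,\phi_2)/\partial(\bar x,\bar y)$ is invertible. Linear changes of $\bar y$ at $M^+$ and of $y-y^-$ at $M^-$ move $p$ and $q$ freely. Hence by (P1) we can assume
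$$d\ne0,\qquad pEq\neq0,\qquad pEy^-\ne0. \tag{3}$$
We unfold the tangency by preceding $T_1$ with the shift $x\mapsto x+\mu$ near $M^-$.

Let $k\to\infty$ through even integers such that $(\gamma/|\gamma|)^k\to1$, and put $\varepsilon=\lambda^k$ and $b=|\gamma|^{-k}$. Then
$$b=o(\varepsilon),\qquad \|A^k\|=o(\varepsilon),\qquad b^{-1}B^{-k}\to E. \tag{4}$$
The first relation is the expansion of areas, $|\lambda\gamma|>1$.

Successive points $(x_n,\xi_n,y_n)$ of an orbit of $T_1T_0^k$ satisfy
$$\varepsilon x_{n-1}+\mu=\phi_1,\qquad y_{n-1}=B^{-k}\phi_2,\qquad \xi_n=\phi_3, \tag{5}$$
where the $\phi_i$ are evaluated at $(x_n,y_n,A^k\xi_{n-1})$.

We seek a fixed point $Q=(x_Q,\xi_Q,y_Q)$ at which $\partial_{\bar x}\phi_1=0$. Since $d\neq0$, the implicit function theorem solves this equation together with the last two equations of (5). The first equation of (5) then defines $\mu=\mu_k$. We have
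$$\mu_k\to0,\qquad Q\to M^+,\qquad y_Q=B^{-k}(y^-+o(1)).$$

Fix $\mu=\mu_k$, and let $X=x-x_Q$, $Y=y-y_Q$, $Z=\xi-\xi_Q$. Then (5) becomes
$$\varepsilon X_{n-1}=\Phi_1,\qquad Y_{n-1}=B^{-k}\Phi_2,\qquad Z_n=\Phi_3. \tag{6}$$
The $\Phi_i$ are evaluated at $(X,Y,W)=(X_n,Y_n,A^kZ_{n-1})$. They have derivatives bounded uniformly in $k$, and
$$\begin{aligned}
\Phi_1&=d_kX^2+p_kY+O(|X|^3+|X||Y|+|Y|^2+|W|),\\
\Phi_2&=q_kX+O(X^2+|Y|+|W|),\\
\Phi_3&=v_kX+O(X^2+|Y|+|W|),
\end{aligned}\tag{7}$$
with $(d_k,p_k,q_k,v_k)\to(d,p,q,v)$.

**Lemma 7.** *There are constants $\delta>0$ and $R>|v|$ such that, for large $k$, the point $Q$ is hyperbolic of index $u+1$. In the box*
$$|X|\le\delta\varepsilon,\qquad |Y|\le\delta\varepsilon^2/R,\qquad |Z|\le R\delta\varepsilon,$$
*the manifold $W^u(Q)$ contains a continuous graph over all $(X,Y)$, and $W^s(Q)$ contains a continuous graph over all $Z$. The backward, respectively forward, orbits of these graphs under $T_1T_0^k$ stay in the box.*

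*Proof.* Put $X=\varepsilon\hat X$, $Y=\varepsilon^2\hat Y$ and $Z=\varepsilon\hat Z$. By (4), (6) and (7), the cross map
$$(\hat X_n,\hat Y_n,\hat Z_{n-1})\mapsto(\hat X_{n-1},\hat Y_{n-1},\hat Z_n)$$
converges in $C^1$, on bounded sets, to
$$(\hat X,\hat Y,\hat Z)\mapsto(d\hat X^2+p\hat Y,\ 0,\ v\hat X).$$
Use the norm $\max(|\hat X|,R|\hat Y|,|\hat Z|/R)$. For $R$ large, $\delta$ small and $k$ large, the cross map fixes $0$ and is $\frac12$-Lipschitz on the $\delta$-ball.

Apply the contraction principle to one-sided sequences. Each $\hat Z_0$ determines a unique forward orbit in the ball, and each $(\hat X_0,\hat Y_0)$ determines a unique backward orbit. These orbits depend continuously on the data and converge exponentially to $0$. The same argument applied to the linearisation gives a stable subspace of dimension $s-1$ and an unstable subspace of dimension $u+1$. ∎

### 3.7 The intersection $W^u(Q)\cap W^s(P)$

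**Lemma 8.** *For large $k$ there is an orbit in $W^u(Q)\cap W^s(P)$. It lies in a neighbourhood of $P\cup\Gamma\cup\Gamma_0$ that shrinks to this set as $k\to\infty$.*

*Proof.* We first find a piece of $W^s(P)$ near $Q$ of the form
$$Y=b\,(e+o(1)),\qquad d\cdot pe<0, \tag{8}$$
where $e$ is a constant vector and the small term is a function of $(X,Z)$.

The manifold $W^s_{loc}(P)$ is given by $Y=-y_Q$, so it has this form with $e=-Ey^-$. If the sign is wrong, we use $\Gamma_0$. Near $(0,0,y_0)$ the manifold $W^s(P)$ contains a graph $y=\eta_0(x,\xi)$ with $\eta_0(0)=y_0$. For a fixed $m$, its preimage under $T_0^{k-m}$ has the form (8) with
$$e=B^mEy_0-Ey^- .$$
We choose $m$ so that $pB^mEy_0$ has the sign of $pEy^-$ and a larger modulus. If $\gamma$ is real, any large even $m$ works, by property 3 of Lemma 6. If $\gamma$ is not real, then $pB^mEy_0=c|\gamma|^m\cos(m\arg\gamma+\varphi)$ with $c\ne0$, and this takes arbitrarily large values of both signs. With this $m$ the sign of $pe$ is reversed, and (8) holds.

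Let $N$ be the number of integers $j\ge1$ with $|\gamma|^{-(1-2^{-j})}\ge|\lambda|$. It is finite because $|\lambda\gamma|>1$, and it does not depend on $k$. Put
$$t_n=b^{\,1-2^{\,n-N-1}},\qquad n=0,\dots,N .$$
Then
$$t_N^2=b,\qquad t_0=o(\varepsilon),\qquad\text{and}\qquad t_{n-1}^2=b\,t_n,\quad t_{n-1}=o(t_n),\quad t_n\ge\varepsilon\quad (1\le n\le N). \tag{9}$$

If $N=0$, then $y_Q=o(\varepsilon^2)$. The point of the unstable graph of Lemma 7 over $(X,Y)=(0,-y_Q)$ lies in $W^s_{loc}(P)$, and we are done.

Let $N\ge1$. We look for an orbit segment of (6) that starts on the unstable graph with $X_0=0$ and ends, after $N$ steps, on the surface (8). Put
$$Y_n=t_n^2\hat Y_n\quad(0\le n\le N),\qquad X_n=t_n\hat X_n,\quad Z_n=t_n\hat Z_n\quad(1\le n\le N).$$
For bounded $\hat Y_0$ we have $Y_0=o(\varepsilon^2)$. So the unstable graph defines $Z_0=O(\varepsilon)$ as a continuous function of $\hat Y_0$.

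By (4) and (9), both $\varepsilon X_{n-1}$ and $A^kZ_{n-1}$ are $o(t_n^2)$ for $1\le n\le N$. Hence (6)–(8) become
$$\begin{aligned}
&d\hat X_n^2+p\hat Y_n=o(1),\qquad \hat Y_{n-1}=Eq\hat X_n+o(1),\qquad \hat Z_n=v\hat X_n+o(1)\qquad(1\le n\le N),\\
&\hat Y_N=e+o(1).
\end{aligned}$$
The errors are continuous in the unknowns and tend to zero uniformly on bounded sets.

The limit system is triangular and reduces to
$$\hat X_N^2=-\frac{pe}{d},\qquad \hat X_{n-1}^2=-\frac{pEq}{d}\,\hat X_n\quad(2\le n\le N).$$
The first right-hand side is positive by (8). By (3), we can choose the signs of $\hat X_N,\dots,\hat X_2$ one after another so that the other right-hand sides are positive too. All the $\hat X_n$ are then non-zero, so this solution is non-degenerate. By the Brouwer degree, the full system has a solution for large $k$.

All points of the segment tend to $M^+$ as $k\to\infty$. The orbit therefore follows $P\cup\Gamma$, and possibly makes one final passage along $\Gamma_0$. ∎

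### 3.8 The intersection $W^u(P)\cap W^s(Q)$

**Lemma 9.** *There are points $M_k\in W^s(Q)$ with $M_k\to M'$. The image of $M_k$ under $T_1T_0^k$ lies on the stable graph of Lemma 7.*

*Proof.* Put $Z_0=\xi'-\xi_Q$, so that $A^kZ_0=o(\varepsilon)$. Let $(X^s(Z),Y^s(Z))$ be the stable graph. By (7), the continuous map
$$Z_1\mapsto\Phi_3\big(X^s(Z_1),Y^s(Z_1),A^kZ_0\big)$$
takes values of norm at most $|v|\delta\varepsilon+o(\varepsilon)$. It therefore maps the ball $|Z_1|\le R\delta\varepsilon$ into itself, and has a fixed point.

For this $Z_1$, the first two equations of (6) give
$$X_0=\varepsilon^{-1}\big(O(\varepsilon^2)+o(\varepsilon)\big)\to0,\qquad Y_0=O(b)\to0 .$$
The point $M_k=(x_Q+X_0,\ \xi',\ y_Q+Y_0)$ is mapped to the stable graph. It tends to $(x^+,\xi',0)$, which is $M'$ by the coincidence. ∎

Fix a small closed ball around $M'$ that contains no other point of $P\cup\Gamma\cup\Gamma'\cup\Gamma_0$. For large $k$ this ball is missed by the orbit of $Q$, by the orbit of Lemma 8, and by all positive iterates of $M_k$.

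Compose the map with a diffeomorphism supported in this ball that takes $M'$ to $M_k$. As $k\to\infty$, this diffeomorphism can be chosen to tend to the identity in $C^\infty$. The past of $\Gamma'$ followed by the future of $M_k$ is now an orbit in $W^u(P)\cap W^s(Q)$. Together with the orbit of Lemma 8, it forms a heterodimensional cycle in $U$ with indices $u$ and $u+1$.

The last assertion of (b) follows from [LT24, Theorem A]. Theorem 1 is proved. ∎

## 4 Proof of Theorem 2

We use the entropy to create a coincidence, and then apply Theorem 1. The idea that large entropy forces overlaps in the weak direction comes from the constructions of blenders in [MS12, ACW21]. Here a single overlap suffices, and we find it by counting.

### 4.1 The horseshoe

We use Katok's theorem [Ka80] in the form of [ACW21, Theorem 3.3]. For every $\delta>0$ there is a horseshoe $\Lambda$ with topological entropy $h>h(\mathfrak m)-\delta$. It has a dominated splitting with the same dimensions as the Oseledets splitting of $\mathfrak m$. On each bundle, all vectors grow under a fixed iterate at rates within $\delta$ of the corresponding exponent.

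The horseshoe is built by shadowing returns to a small part of a Pesin block, so it is homoclinically related to $\mathfrak m$ (see [BCS22, Section 2]). Hence it is also related to the periodic orbit $O$ that has the tangency.

Take a periodic point $P\in\Lambda$. After choosing $\delta$ small and replacing $f$ by $f^{-1}$ if necessary, we have
$$|\lambda\gamma|\ge1\ \text{ at } P,\qquad h>\chi^-+2\delta .$$
Indeed, if $\chi^-\neq\chi^+$, choose the time direction in which $\chi^-<\chi^+$. If $\chi^-=\chi^+$, choose the one in which $|\lambda\gamma|\geq1$. Fix $h'\in(\chi^-+2\delta,h)$, and put $\kappa=h'-\chi^--2\delta$.

Let $K_0$ be the non-transverse cycle formed by $O$, its orbit of tangency, $P$, and transverse orbits between $O$ and $P$. If $P$ is not s-simple, then $K_0$ satisfies (1), and Theorem 1 applies.

So let $P$ be s-simple. Let $\ell$ be the eigen-covector of $\lambda$ in a chart on $W^s_{loc}(P)$ centred at $P$. Since $f$ is $C^2$, the limit $x=\lim\lambda^{-n}\ell\circ T_0^n$ exists in $C^1$. It satisfies $dx(P)=\ell$, and its level sets are the strong-stable leaves.

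Let $z\in\Lambda$, and suppose that $f^jz$ lies in $W^s_{loc}(P)$ close to $P$. Then on the stable disc of $z$ of a small fixed radius,
$$\|d(x\circ f^j)\|\ge c\,e^{-(\chi^-+2\delta)j}. \tag{10}$$
To see this, note that $\ell$ annihilates all stable bundles of the splitting except the weakest one. By domination, a narrow cone about the annihilator of those bundles is invariant under pull-back by an iterate of $f$ along the local stable manifolds of $\Lambda$. Covectors in this cone shrink at a rate at most $\chi^-+2\delta$. Near $P$, the covector $dx$ lies in this cone.

### 4.2 Two homoclinic orbits on close leaves

Identify $\Lambda$ with an irreducible subshift of finite type. It has at most $Ce^{hj}$ words of length $j$.

For $n$ a large multiple of the period of $P$, let $\Omega_n$ be the set of sequences that agree with $P$ outside $[0,n)$. Then $\#\Omega_n\ge ce^{hn}$. Fix $n_0$ so that $f^{n+n_0}\omega$ lies in $W^s_{loc}(P)$ close to $P$ for all $\omega\in\Omega_n$, and put
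$$x_\omega=x(f^{n+n_0}\omega).$$

Let $l=\lfloor\beta n\rfloor$, where $\beta>0$ is small. A *window* of $\omega$ is a subword $\omega[i,i+l)$. It is *inner* if $[i,i+l)\subset[0,n)$. There are constants $c_0>0$ and $L>1$ such that points of $\Lambda$ whose windows at position $0$ differ are at distance at least $10\varrho$, where $\varrho=c_0L^{-l}$.

**Lemma 10.** *For large $n$ there are $\omega,\omega'\in\Omega_n$ and a point $z=f^i\omega$, $0\le i<n$, such that $|x_\omega-x_{\omega'}|\le e^{-h'n}$. Moreover, $z$ is at distance at least $3\varrho$ from $K_0$, from the orbit of $\omega'$, and from the rest of its own orbit.*

*Proof.* Call $\omega$ *good* if none of its inner windows occurs at another position.

Suppose the inner window at $i$ also occurs at $j\ne i$. Since the tails are periodic, we can take $j$ among $O(n)$ values. Given $i$ and $j$, the letters of this window are determined one by one by the letters outside it. So at most $Cn^2e^{h(n-l)}$ sequences are not good, which is a vanishing proportion of $\Omega_n$.

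The numbers $x_\omega$ are bounded. Hence some interval of length $e^{-h'n}$ contains $x_\omega$ for at least $ce^{(h-h')n}$ good sequences. Let $\omega'$ be one of them.

Let $\mathcal W$ consist of all windows of $\omega'$, together with the windows at position $0$ of the points of $\Lambda$ lying within $3\varrho$ of $K_0$. Edges converge exponentially to vertices, so $K_0$ is covered by $O(n)$ balls of radius $\varrho$. Each ball contributes at most one word, since $8\varrho<10\varrho$. Thus $\#\mathcal W=O(n)$.

A sequence in $\Omega_n$ is determined by $\lceil n/l\rceil$ of its inner windows, and this number is bounded. So only polynomially many sequences have all their inner windows in $\mathcal W$. Therefore one of the good sequences found above, $\omega$, has an inner window $\omega[i,i+l)\notin\mathcal W$. The point $z=f^i\omega$ has the required properties. ∎

### 4.3 The perturbation

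Let $j=n+n_0-i$. By (10) and Lemma 10, the stable disc of $z$ contains a point $z'$ with
$$x(f^jz')=x_{\omega'},\qquad \mathrm{dist}(z,z')\le Ce^{-\kappa n}.$$

Fix any finite $r'\le r$, and choose $\beta$ so that $\beta r'\ln L<\kappa$. There is a diffeomorphism $\tau$, supported in the $\varrho$-ball around $z$, with $\tau(z)=z'$ and
$$\|\tau-\mathrm{id}\|_{C^{r'}}\le Ce^{-\kappa n}\varrho^{-r'}\to0\qquad(n\to\infty).$$

The positive iterates of $z'$ stay within $Ce^{-\kappa n}=o(\varrho)$ of those of $z$, so they miss the support of $\tau$. So do the negative iterates of $z$, the orbit of $\omega'$, and $K_0$.

Hence $g=\tau\circ f$ retains the cycle $K_0$, the multipliers of $P$, and the homoclinic orbit of $\omega'$. It has a second homoclinic orbit, formed by the past of $z$ and the future of $z'$. The points $f^jz'$ and $f^{n+n_0}\omega'$ lie on these two different orbits and in one strong-stable leaf of $f$. Their forward orbits are the same for $g$ as for $f$, so they also lie in one leaf of $g$.

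Adding the two orbits to $K_0$ gives a non-transverse cycle of $g$ that satisfies (1). By Theorem 1, $g$ is a $C^r$ limit of diffeomorphisms with robust heterodimensional dynamics. Since $g$ can be taken arbitrarily $C^r$-close to $f$, the same is true of $f$. Theorem 2 is proved. ∎
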